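\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title[Nonsingular forms over power series fields]
{Zeros of nonsingular forms over power series fields in two variables in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
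Let $k$ be a $C_i$ field of any characteristic. We prove that every nonsingular form of degree $d$ in more than $d^{i+2}$ variables over $k\lau{t,u}$, or over a finite extension of this field, has a nontrivial zero. This gives the optimal bounds $d^2$ over $\overline{\FF}_p\lau{t,u}$ and $d^3$ over $\FF_q\lau{t,u}$. The proof rests on an analogue of Greenberg's approximation theorem for separably rationally connected varieties, valid over every complete regular local ring of dimension two.
\end{abstract}

\maketitle

\section{Statement of the Theorem}\label{sec-state}

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. If $k$ is $C_i$, then $k(t)$ and $k\lau{t}$ are $C_{i+1}$, \cite{Lang}, \cite{Nagata}, \cite{Greenberg}. It is an old question whether the fraction field $k\lau{t,u}$ of $k\pow{t,u}$ obeys the corresponding bound $d^{i+2}$; see \cite{CDLR} and \cite{CTOP} for algebraically closed $k$. We prove that it does for nonsingular forms. The point of the result is that it places no restriction on the characteristic, the degree, or the $C_i$ field $k$. In particular $k$ may be finite or imperfect.

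The main tool is an approximation theorem. Recall that a smooth, projective, connected variety over an algebraically closed field is \emph{separably rationally connected} if it receives a \emph{very free} morphism from $\PP^1$, that is, one along which the tangent bundle is ample.

\begin{defn}\label{defn-approx}
Let $R$ be a domain, let $c\in R$, and let $F=(F_1,\dots,F_s)$ be forms of degree $d$ in $N$ variables over $R$. A \emph{$c$-approximate zero} of $F$ is a nonzero vector $x\in R^N$ such that every $F_j(x)$ lies in the ideal $c\cdot(x_1,\dots,x_N)^d$.
\end{defn}

Over a complete discrete valuation ring one can divide $x$ by a generator of the ideal $(x_1,\dots,x_N)$. Greenberg's theorem \cite{Greenberg} then gives $c\neq0$ such that existence of a $c$-approximate zero implies existence of a nontrivial zero. In dimension two this division is impossible, and $x$ may vanish at the closed point to an order far larger than that of $c$. We show in Theorem \ref{thm-approx} that such a $c$ exists nevertheless when $F$ defines a smooth, separably rationally connected variety.

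Let $K$ be a field and let $i\geq0$ be an integer. We consider closed subschemes $X\subset\PP^{N-1}_K$ of three kinds.
\begin{enumerate}
\item[Case 1.] $X$ is a smooth hypersurface of degree $d$, and $N>d^{i+2}$.
\item[Case 2.] $X$ is a hypersurface of degree $d$ whose nonsmooth locus has dimension $\sigma\geq0$, and $N>d^{i+2}+\sigma+1$.
\item[Case 3.] $X$ is a smooth complete intersection of $\ell$ hypersurfaces of degree $d$, with $N>\ell d^{i+2}$, and the characteristic of $K$ is $0$ or greater than $d$.
\end{enumerate}

\begin{thm}\label{thm-main}
Let $K$ be the fraction field of a two-dimensional, excellent, Henselian local domain that contains a field and whose residue field is $C_i$. For example, $K$ may be any finite extension of $k\lau{t,u}$, where $k$ is $C_i$. In each of Cases 1 to 3, the scheme $X$ has a $K$-point.
\end{thm}

We complete the proof in Section \ref{sec-zeros}. Singular forms outside Case 2 are not covered, so we do not prove that $K$ is a $C_{i+2}$ field. The missing step is that a singular hypersurface in positive characteristic is not known to contain a suitable separably rationally connected subvariety.

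\begin{rmk}\label{rmk-hist}
The closest earlier results are the following.
\begin{enumerate}
\item[(i)] Choi, Dai, Lam and Reznick obtained the bound $d^2$ for \emph{diagonal} forms over $\mathbb{C}\lau{t,u}$, \cite{CDLR}. They use Weierstrass preparation to make the coefficients polynomial in one variable, absorbing units into $d$-th powers. This covers quadratic forms, whose theory over such fields is developed in \cite{CTOP}. We also use Weierstrass division, but for a general form it produces only approximate zeros.
\item[(ii)] Brauer's method passes from diagonal forms to arbitrary forms, \cite{Brauer}, \cite{Wooley}. The resulting bounds are doubly exponential in $d$. In positive characteristic we know of no earlier bound for nonsingular forms that is polynomial in $d$.
\item[(iii)] The linear bound in Greenberg's theorem does not extend to general systems of equations over $k\pow{t,u}$, \cite{Rond}.
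\item[(iv)] Smooth complete intersections of Fano index at least $2$ are separably rationally connected when the characteristic exceeds their degrees, \cite{STZ}. For Case 1 we need this property in small characteristic as well, and we prove it in Proposition \ref{prop-SRC}.
\end{enumerate}
\end{rmk}

\begin{rmk}\label{rmk-sharp}
The bound in Case 1 is optimal for $k\lau{t,u}$ whenever $k$ has an anisotropic form $\phi$ of degree $d$ in $d^i$ variables. This holds for algebraically closed fields with $i=0$ and for finite fields with $i=1$. Indeed, put
$$f_0=\sum_{0\leq a,b<d}t^au^b\phi(X_{a,b}),$$
with disjoint blocks of variables $X_{a,b}$. On every primitive vector over $k\lau{t}\pow{u}$, the value of $f_0$ has $u$-adic valuation less than $d$. So $f_0+u^dg$ is anisotropic for every form $g$ of degree $d$ over $k\pow{t,u}$, and it is nonsingular for general $g$.
\end{rmk}

\section{Teeth and Rational Points}\label{sec-teeth}

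An approximate zero becomes a nowhere vanishing vector on a blowing up of $\Spec R$. There Hensel's lemma corrects it locally to an exact zero, and the obstruction to gluing the corrections is a coherent $H^1$. We remove the obstruction by allowing simple poles, and we realize each pole by a rational curve. This is the attachment of teeth to a comb, as in \cite{KMM}, \cite{GHS} and \cite{K04}, carried out by formal patching in the style of \cite{HH}. A complex analytic counterpart of the construction appears in \cite{DGX}. The essential point here is that the loss of precision is bounded independently of the blowing up. No model of the degenerate fibers is needed.

We begin with a version of Newton's method due to Elkik \cite{Elkik}.

\begin{defn}\label{defn-h}
Let $S$ be a Noetherian ring and let $Q$ be a column of polynomials in $S[w]=S[w_1,\dots,w_m]$. Denote by $J_Q$ its Jacobian matrix and by $\mf a$ the ideal generated by its entries. Denote by $\mf h_Q$ the ideal of all $g\in S[w]$ for which there is a matrix $G$ over $S[w]$ with
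$$J_Q\,G\,Q\equiv gQ\pmod{\mf a^2}.$$
It contains $\mf a$. For a point $w$ with coordinates in an $S$-algebra $A$, denote by $\mf h_Q(w)$ the ideal of $A$ generated by the values of the elements of $\mf h_Q$.
\end{defn}

If $\Delta$ lies in the Jacobson radical of $A$, then for every ideal $\mf h$ of polynomials,
\begin{equation}\label{eq-stable}
\Delta^b\in\mf h(w)\ \text{ and }\ w'\equiv w \bmod\Delta^{b+1}\quad\Longrightarrow\quad\Delta^b\in\mf h(w').
\end{equation}

\begin{lem}\label{lem-Newton}
\emph{(i)} If $S[w]/\mf a$ is smooth over $S$ at a prime $\mf p\supset\mf a$, then $\mf h_Q\not\subset\mf p$.

\emph{(ii)} Let $A$ be an $S$-algebra that is $\Delta$-adically complete and separated for a nonzerodivisor $\Delta$. Let $w\in A^m$ satisfy $\Delta^b\in\mf h_Q(w)$ and $Q(w)\equiv0\bmod\Delta^n$, where $n>2b$. Then $Q$ has a zero in $A^m$ congruent to $w$ modulo $\Delta^{n-b}$.
\end{lem}

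\begin{proof}
(i) The differential $\mathrm d:\mf a/\mf a^2\to(S[w]/\mf a)^m$ is split injective at $\mf p$. Clearing denominators in a splitting gives a linear map $\rho$ in the opposite direction and $g\notin\mf p$ with $\rho\circ\mathrm d=g$. Express the images under $\rho$ of the basis vectors in terms of $Q$. The coefficients form the required matrix $G$.

(ii) There is a matrix $G$ over $A$ with $J_Q(w)GQ(w)\equiv\Delta^bQ(w)\bmod\Delta^{2n}$. Put $w'=w-\Delta^{-b}GQ(w)$. Then $w'\equiv w\bmod\Delta^{n-b}$, and Taylor's formula gives $Q(w')\equiv0\bmod\Delta^{2n-2b}$. We have $2n-2b>n$, and $\Delta^b\in\mf h_Q(w')$ by \eqref{eq-stable}. Iterate and pass to the limit.
\end{proof}

\begin{hyp}\label{hyp-X}
Let $(R,\mf m)$ be a complete regular local ring of dimension $2$ with fraction field $K$. Let $F=(F_1,\dots,F_s)$ be forms of degree $d\geq1$ in $R[X_1,\dots,X_N]$, and let $\mc X\subset\PP^{N-1}_R$ be their zero scheme. Let $\Delta$ be a nonzero element of $\mf m$ such that, over $R[1/\Delta]$, the scheme $\mc X$ is smooth with separably rationally connected geometric fibers of positive dimension.
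\end{hyp}

Such a $\Delta$ exists as soon as the generic fiber has these properties, \cite[IV.3.11]{K96}. We assume Hypothesis \ref{hyp-X} for the rest of the section. The affine cone $\mc C=\Spec R[X]/(F)$ is smooth over $R$ wherever some $\Delta X_j$ is invertible. By Lemma \ref{lem-Newton}(i), the ideal $\mf h_F$ contains a power of each $\Delta X_j$. We replace $\Delta$ by a power so that $\Delta\in\mf h_F(y)$ for every unimodular vector $y$ over every $R$-algebra. Lemma \ref{lem-Newton}(ii) now gives the following.

\begin{lem}\label{lem-Hensel}
Let $A$ be a $\Delta$-adically complete and separated $R$-algebra in which $\Delta$ is a nonzerodivisor. Let $y\in A^N$ be unimodular with $F(y)\equiv0\bmod\Delta^n$, where $n\geq3$. Then $F$ has a zero congruent to $y$ modulo $\Delta^{n-1}$. \qed
\end{lem}

\begin{notat}\label{notat-Q}
For $e\geq1$ and $N$-tuples of variables $y,w_1,\dots,w_e$, put
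$$\Phi(y,w;z)=y+w_1z+\dots+w_ez^e.$$
Denote by $Q_e(y,w)$ the column of coefficients of $z,\dots,z^{de}$ in $F(\Phi(y,w;z))$. Regard it as a system in the variables $w$ over $S=R[y]/(F)$, and denote its zero scheme by $\mc H_e\to\mc C$. Denote by $\mf h_e\subset R[y,w]$ the inverse image of $\mf h_{Q_e}$.
\end{notat}

A field is \emph{large} if every smooth connected variety over it with a rational point has a Zariski dense set of rational points. Every field with a nontrivial Henselian valuation is large, \cite{Pop}. We use the following theorem of Koll\'ar, \cite[Theorem 1.4]{K99}, \cite[Theorem 23]{K04}. If $Y$ is smooth, projective and geometrically separably rationally connected over a large field $L$, and if $\eta\in Y(L)$, then there is a very free $L$-morphism $\PP^1_L\to Y$ sending $0$ to $\eta$.

\begin{lem}\label{lem-large}
Let $R[1/\Delta]\to L$ be a homomorphism to a large field. Let $y,v\in L^N$ satisfy $y\neq0$, $F(y)=0$ and $J_F(y)v=0$. Then for some $e$ there is an $L$-point $(y,w)$ of $\mc H_e$ at which $\mc H_e\to\mc C$ is smooth, and such that $w_1+\lambda y=v$ for some $\lambda\in L$.
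\end{lem}

\begin{proof}
Let $\xi=[y]\in\mc X(L)$, and let $\bar v$ be the tangent vector at $\xi$ defined by $v$. Let $Y$ be the blowing up of $\mc X_L$ at $\xi$. It is again geometrically separably rationally connected. Let $\eta$ be an $L$-point of the exceptional divisor corresponding to a tangent line that contains $\bar v$.

Choose a very free $\varphi:\PP^1_L\to Y$ with $\varphi(0)=\eta$. Since $H^1(\PP^1,\varphi^*T_Y(-2))=0$, the map $\Hom(\PP^1,Y;0\mapsto\eta)\to T_\eta Y$ given by the derivative at $0$ is smooth at $\varphi$, \cite[II.1.7]{K96}. As $L$ is large, we may therefore choose $\varphi$ very free and transverse at $0$ to the exceptional divisor. Let $\psi:\PP^1_L\to\mc X_L$ be the composite. It is very free, because $\varphi^*T_Y\to\psi^*T_{\mc X_L}$ is generically an isomorphism. Its derivative at $0$ spans the line $\eta$. Rescale the coordinate $z$ if $\bar v\neq0$, and replace $z$ by $z^2$ if $\bar v=0$. Then $\psi'(0)=\bar v$. Write $\psi=[\Phi(y,w;z)]$, where $e=\deg\psi$. Then $v-w_1\in Ly$.

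Consider the open subscheme of $\mc H_e$ where the degree $e$ homogenization of $\Phi$ has no base point. It is the base change of evaluation at $0$, $\Hom_e(\PP^1_R,\mc X)\to\mc X$, along the projection from the punctured cone to $\mc X$. Evaluation is smooth at $\psi$ because $H^1(\PP^1,\psi^*T_{\mc X_L}(-1))=0$.
\end{proof}

\begin{defn}\label{defn-tooth}
Let $A$ be an $R$-algebra, and let $y,v\in A^N$ with $F(y)=0$. A \emph{tooth of height at most $h$} for $(y,v)$ consists of integers $1\leq e\leq h$ and $0\leq a\leq h$, together with $w\in(A^N)^e$ and $\lambda\in A$, such that
$$Q_e(y,w)=0,\qquad\Delta^h\in\mf h_e(y,w),\qquad w_1+\lambda y\equiv\Delta^av\pmod{\Delta^{a+1}}.$$
\end{defn}

The next proposition supplies the uniformity. Deducing such bounds from ultraproducts is a standard technique, cf.\ \cite{BDLD}.

\begin{prop}\label{prop-uniform}
There is an integer $h\geq1$ with the following property. Let $\OO$ be a complete discrete valuation ring dominating $R$. Let $y\in\OO^N$ be a unimodular zero of $F$, and let $v\in\OO^N$ satisfy $J_F(y)v\equiv0\bmod\Delta^h$. Then $(y,v)$ has a tooth of height at most $h$.
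\end{prop}

\begin{proof}
Otherwise choose a counterexample $(\OO_h,y_h,v_h)$ for each $h$, and let $(\OO^*,y,v)$ be a nonprincipal ultraproduct of these. The $R$-algebra $\OO^*$ is a Henselian valuation ring in which $\Delta$ is a nonzero nonunit. The ideal $\mf n=\bigcap_n\Delta^n\OO^*$ is prime, and the localization at $\mf n$ is $\OO^*[1/\Delta]$. This localization is a Henselian valuation ring with maximal ideal $\mf n$. Its residue field $L$ has the nontrivial Henselian valuation ring $\OO^*/\mf n$, so $L$ is large.

The vector $y$ is a unimodular zero of $F$, and $J_F(y)v\equiv0\bmod\mf n$. Apply Lemma \ref{lem-large} over $L$. By smoothness and the Henselian property, the resulting point lifts to a point $(y,w)$ of $\mc H_e$ over $\OO^*[1/\Delta]$. Lifting $\lambda$ arbitrarily, we have $w_1+\lambda y\equiv v\bmod\mf n$.

Replace $w_j$ by $\Delta^{aj}w_j$ and $\lambda$ by $\Delta^a\lambda$, with $a$ so large that all coordinates lie in $\OO^*$. Now $w_1+\lambda y\equiv\Delta^av\bmod\mf n$. Over $R[1/\Delta]$ the substitution on $w$ is a $\mc C$-automorphism of $\mc H_e$, so the new point is still in the smooth locus. By Lemma \ref{lem-Newton}(i), the ideal $\mf h_e(y,w)$ of $\OO^*$ contains a power $\Delta^b$. Since $\mf h_e$ is finitely generated, \L o\'s's theorem shows that $(y_h,v_h)$ has a tooth of height at most $\max(a,b,e)$ for infinitely many $h$. This is a contradiction.
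\end{proof}

\begin{notat}\label{notat-patch}
Let $W\to\Spec R$ be a composition of one or more blowings up at closed points. Denote by $Z_n$ the Cartier divisor defined by $\mf m^n\OO_W$, and put $Z=Z_1$. The reduced components of $Z$ are projective lines over finite extensions of $R/\mf m$. Let $\Sigma$ be a finite set of closed points of $Z$ that meets every component, and such that no point of $\Sigma$ lies on two components. Then $V=Z\setminus\Sigma$ is affine.

For $P\in\Sigma$, choose $\pi_P\in\OO_{W,P}$ restricting to a uniformizer on the component through $P$. Denote by $D_P$ the prime divisor of $W$ that it defines. This divisor is integral and finite over the Henselian ring $R$, hence local. So it meets $Z$ only at $P$. Put
$$A_V=\varprojlim\Gamma(V,\OO_{Z_n}),\qquad A_P=\widehat{\OO}_{W,P},\qquad A'_P=\varprojlim\,(A_P/\mf m^nA_P)[1/\pi_P].$$
These rings are Noetherian, $\mf m$-adically complete and $R$-torsion free, so Lemmas \ref{lem-Newton}(ii) and \ref{lem-Hensel} apply to them. Both $A_V$ and $A_P$ map to $A'_P$, which is a discrete valuation ring flat over $\OO_{W,P}$. For an invertible sheaf $\mc G$ on $W$, denote the corresponding modules by $\mc G_V$, $\mc G_P$ and $\mc G'_P$.
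\end{notat}

\begin{lem}\label{lem-patch}
The difference of the restriction maps,
$$\partial:\mc G_V\oplus\bigoplus_{P\in\Sigma}\mc G_P\longrightarrow\bigoplus_{P\in\Sigma}\mc G'_P,$$
has kernel $H^0(W,\mc G)$. It is surjective if $H^1(Z,\mc G|_Z)=0$.
\end{lem}

\begin{proof}
The curve $Z_n$ is Cohen--Macaulay. So the local cohomology of $\mc G|_{Z_n}$ at $P$ vanishes in degree $0$, and in degree $1$ it is the cokernel of the injection $\mc G_P/\mf m^n\mc G_P\to\mc G'_P/\mf m^n\mc G'_P$. Since $V$ is affine, the local cohomology sequence shows that the analogue of $\partial$ on $Z_n$ has kernel $H^0(Z_n,\mc G)$ and cokernel $H^1(Z_n,\mc G)$. The first assertion follows from the theorem on formal functions. Under the vanishing hypothesis, $\partial$ is surjective modulo $\mf m$. It is then surjective by $\mf m$-adic completeness.
\end{proof}

\begin{thm}\label{thm-approx}
Assume Hypothesis \ref{hyp-X}. There is a power $c$ of $\Delta$ such that, if $F$ has a $c$-approximate zero, then $\mc X$ has a $K$-point.
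\end{thm}

\begin{proof}
Let $h$ be as in Proposition \ref{prop-uniform}, and put
$$r=2h+1,\qquad n_0=r+h,\qquad c=\Delta^{n_0+1}.$$
Let $x$ be a $c$-approximate zero.

\medskip\noindent
\emph{Step 1. The tangent sheaf.}
Every nonzero ideal of $R$ becomes invertible after finitely many blowings up at closed points. Choose $W$ as in Notation \ref{notat-patch} so that $\mc L=(x_1,\dots,x_N)\OO_W$ is invertible. Then $x$ is a nowhere vanishing section of $\mc L^{\oplus N}$, and $F(x)$ is a section of $c(\mc L^d)^{\oplus s}$. Define a coherent sheaf
$$\mc T=\{\xi\in\mc L^{\oplus N}:J_F(x)\xi\in\Delta^r(\mc L^d)^{\oplus s}\}.$$
Since $W$ is projective over $R$, there are an invertible sheaf $\mc M$ and a surjection $(v_1,\dots,v_q):\mc M^{\oplus q}\to\mc T$.

Choose an affine open $U\subset W$ on which $\mc L$ and $\mc M$ are trivial, and which contains the generic points and the intersection points of the components of $Z$. Fix trivializations over $U$. They identify $x$ and each $v_j$ with vectors in $\OO(U)^N$, and $x$ is unimodular.

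\medskip\noindent
\emph{Step 2. The teeth.}
Let $E$ be a component of $Z$, and let $1\leq j\leq q$. By Lemma \ref{lem-Hensel}, $F$ has a zero $y\equiv x\bmod\Delta^{n_0}$ over the completion of the discrete valuation ring $\OO_{W,E}$. We have $J_F(y)v_j\equiv0\bmod\Delta^r$. Proposition \ref{prop-uniform} gives a tooth for $(y,v_j)$ of height at most $h$. Approximate its coordinates modulo $\Delta^r$ by elements of $\OO_{W,E}$. Using \eqref{eq-stable} and faithful flatness, we obtain data $(e,a,w^0,\lambda)$ over $\OO_{W,E}$, with $a\leq h$, such that
\begin{equation}\label{eq-tooth}
Q_e(x,w^0)\equiv0\bmod\Delta^r,\quad\Delta^h\in\mf h_e(x,w^0),\quad w^0_1+\lambda x\equiv\Delta^av_j\bmod\Delta^{a+1}.
\end{equation}
These data are regular, and \eqref{eq-tooth} holds in $\OO_{W,P}$, at all but finitely many closed points $P$ of $E$.

Choose pairwise disjoint finite sets $\Sigma_1,\dots,\Sigma_q\subset U\cap Z$, each meeting every component. We require that each point of $\Sigma_j$ lie on a single component $E$ and be one of the points just described for $(E,j)$. Put $D_j=\sum_{P\in\Sigma_j}D_P$. By taking enough points on every component, we arrange that
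\begin{equation}\label{eq-van}
H^1(Z,\mc M(D_j)|_Z)=0\qquad(1\leq j\leq q).
\end{equation}
This is possible because $\mc M|_Z$ has a finite filtration whose graded pieces are coherent sheaves on the reduced components. Put $\Sigma_0=Z\setminus U$, and apply Notation \ref{notat-patch} with $\Sigma=\Sigma_0\sqcup\Sigma_1\sqcup\dots\sqcup\Sigma_q$. Each $P\in\Sigma\setminus\Sigma_0$ comes with an index $j$ and data $(e,a,w^0,\lambda)$. We suppress their dependence on $P$.

\medskip\noindent
\emph{Step 3. Local solutions.}
For $n\geq n_0$, a \emph{solution of level $n$} consists of vectors $y_V\in A_V^N$ and $y_P\in\mc L_P^{\oplus N}$ for $P\in\Sigma$, together with $w_P\in(A_P^N)^e$ and $\epsilon_P\in\Delta^rA_P$ for $P\in\Sigma\setminus\Sigma_0$, satisfying (a) to (c) below. For $P\in\Sigma_0$ put $\tilde y_P=y_P$. For $P\in\Sigma\setminus\Sigma_0$ put
$$\Psi_P(z)=(1+\lambda z)\,\Phi(y_P,w_P;z),\qquad\tilde y_P=\Psi_P(\epsilon_P/\pi_P).$$
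\begin{enumerate}
\item[(a)] The vectors $y_V$ and $y_P$ are zeros of $F$ congruent to $x$ modulo $\Delta^r$.
\item[(b)] For $P\in\Sigma\setminus\Sigma_0$, we have $Q_e(y_P,w_P)=0$ and $w_P\equiv w^0\bmod\Delta^{h+1}$.
\item[(c)] For $P\in\Sigma$, we have $y_V\equiv\tilde y_P\bmod\Delta^n$ in $(\mc L'_P)^{\oplus N}$.
\end{enumerate}
Conditions (a) and (b) imply that $F(\tilde y_P)=0$ and that $\tilde y_P\equiv x\bmod\Delta^r$ over $A'_P$. Combined with \eqref{eq-stable} and \eqref{eq-tooth}, they also give
\begin{equation}\label{eq-deriv}
\Delta^h\in\mf h_e(y_P,w_P),\qquad\Psi_P'(0)\equiv\Delta^av_j\pmod{\Delta^{a+1}}.
\end{equation}

A solution of level $n_0$ exists. Lemma \ref{lem-Hensel} gives $y_V$ and $y_P$ congruent to $x$ modulo $\Delta^{n_0}$. Then $Q_e(y_P,w^0)\equiv0\bmod\Delta^{2h+1}$ and $\Delta^h\in\mf h_e(y_P,w^0)$, so Lemma \ref{lem-Newton}(ii) gives $w_P$. Take $\epsilon_P=0$.

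\medskip\noindent
\emph{Step 4. Raising the level.}
Given a solution of level $n$, write $y_V-\tilde y_P=\Delta^n\mu_P$. Both $y_V$ and $\tilde y_P$ are zeros of $F$ congruent to $x$ modulo $\Delta^r$, and $n\geq r$. Taylor's formula gives $J_F(x)\mu_P\equiv0\bmod\Delta^r$. By flatness, $\mu_P\in\mc T\otimes A'_P$. Hence $\mu_P=\sum_jv_j(s_{P,j})$ with $s_{P,j}\in\mc M'_P$.

For each $j$, apply Lemma \ref{lem-patch} and \eqref{eq-van} to the family $(s_{P,j})_{P\in\Sigma}$ and the sheaf $\mc M(D_j)$. Summing over $j$ gives
\begin{equation}\label{eq-split}
\mu_P=-\xi_V+\xi_P+
\begin{cases}
0,&P\in\Sigma_0,\\
\eta_Pv_j/\pi_P,&P\in\Sigma_j,\ j\geq1.
\end{cases}
\end{equation}
Here $\xi_V$ is in the image of $\mc M_V^{\oplus q}$, each $\xi_P$ is in the image of $\mc M_P^{\oplus q}$, and $\eta_P\in A_P$.

We have $F(y_V+\Delta^n\xi_V)\equiv0\bmod\Delta^{n+r}$, and likewise at each $P$. Lemma \ref{lem-Hensel} gives zeros of $F$ with
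$$y_V^+\equiv y_V+\Delta^n\xi_V,\qquad y_P^+\equiv y_P+\Delta^n\xi_P\pmod{\Delta^{n+1}}.$$
Now let $P\in\Sigma_j$ with $j\geq1$. We have $Q_e(y_P^+,w_P)\equiv0\bmod\Delta^n$. By \eqref{eq-deriv}, \eqref{eq-stable} and Lemma \ref{lem-Newton}(ii), there is $w_P^+\equiv w_P\bmod\Delta^{n-h}$ with $Q_e(y_P^+,w_P^+)=0$. Put
$$\epsilon_P^+=\epsilon_P+\Delta^{n-a}\eta_P.$$
Since $n-a\geq n-h\geq r\geq h+1$, we have $\epsilon_P^+\in\Delta^rA_P$, and the new data satisfy (a) and (b).

It remains to check (c). Put $z=\epsilon_P/\pi_P$ and $z^+=\epsilon_P^+/\pi_P$. Both lie in $\Delta^rA'_P$. The coefficients of $\Psi_P^+-\Psi_P$ are divisible by $\Delta^{n-h}$, and $r>h$. Hence
$$\Psi_P^+(z^+)-\Psi_P(z^+)\equiv y_P^+-y_P\equiv\Delta^n\xi_P\pmod{\Delta^{n+1}}.$$
Also $\Psi_P(z^+)-\Psi_P(z)$ is the product of $z^+-z=\Delta^{n-a}\eta_P/\pi_P$ with a vector congruent to $\Psi_P'(0)$ modulo $\Delta^r$. By \eqref{eq-deriv},
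$$\Psi_P(z^+)-\Psi_P(z)\equiv\Delta^n\eta_Pv_j/\pi_P\pmod{\Delta^{n+1}}.$$
Adding these congruences and using \eqref{eq-split} gives $y_V^+\equiv\tilde y_P^+\bmod\Delta^{n+1}$. For $P\in\Sigma_0$ this follows directly from \eqref{eq-split}. So we have a solution of level $n+1$, congruent to the previous one modulo $\Delta^{n-h}$.

\medskip\noindent
\emph{Step 5. The limit.}
The solutions converge $\Delta$-adically. In the limit (a) and (b) hold, and $y_V=\tilde y_P$ over $A'_P$ for every $P\in\Sigma$. Put $D=D_1+\dots+D_q$. Each $\tilde y_P$ has a pole of order at most $h+1$ along $D$. By Lemma \ref{lem-patch}, these vectors come from a vector
$$y\in H^0\bigl(W,\mc L((h+1)D)\bigr)^{\oplus N}\subset K^N.$$
Over the fraction field of any $A'_P$, which contains $K$, we see that $y\neq0$ and $F(y)=0$.
\end{proof}

\section{Approximate Zeros}\label{sec-zeros}

We first produce approximate zeros by Weierstrass division. We then verify separable rational connectedness in Case 1. Finally we pass to finite extensions by Weil restriction.

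\subsection{Smooth Families}

\begin{prop}\label{prop-transfer}
Let $k$ be a field, and let $B\subset\mathbb{A}^m_k$ be the nonvanishing locus of a polynomial $\delta$. Let $\mc Y\to B$ be a smooth projective morphism with separably rationally connected geometric fibers of positive dimension. If the fiber over every $k\lau{t}(u)$-point of $B$ has a rational point, then so does the fiber over every $k\lau{t,u}$-point.
\end{prop}

\begin{proof}
Put $R=k\pow{t,u}$. Write the given point as $b=(\beta_1/\beta_0,\dots,\beta_m/\beta_0)$ with $\beta\in R^{m+1}$. Embed $\mc Y$ in a projective space over $B$, and choose defining forms of a common degree $d$ with coefficients polynomial on $\mathbb{A}^m_k$. Clearing denominators gives forms $F_j(\beta;X)$ whose coefficients are polynomials in $\beta$ over $k$. Put $\tilde\delta(\beta)=\beta_0^{1+\deg\delta}\delta(b)$. This is a polynomial in $\beta$, and its value is nonzero. Let $c\in\mf m$ be given by Theorem \ref{thm-approx} for the forms $F_j(\beta;X)$, and put $c'=c\,\tilde\delta(\beta)$.

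The element $c'$ has finitely many prime factors, so some $t'=t-u^\nu$ with $\nu\geq1$ does not divide it. Weierstrass division gives
$$R=k\pow{t'}[u]+c'R.$$
Choose $\beta'\equiv\beta\bmod c'$ with coordinates in $k\pow{t'}[u]$. Then $\tilde\delta(\beta')$ is a unit multiple of $\tilde\delta(\beta)$, so $\beta'$ defines a $k\lau{t'}(u)$-point of $B$. By assumption the forms $F_j(\beta';X)$ have a common nonzero zero $x$, which we may take over $k\pow{t'}[u]$. Now
$$F_j(\beta;x)=F_j(\beta;x)-F_j(\beta';x)\in c\cdot(x_1,\dots,x_N)^d.$$
Thus $x$ is a $c$-approximate zero, and Theorem \ref{thm-approx} applies.
\end{proof}

\subsection{Smooth Hypersurfaces}

The obstruction to very freeness of a curve on a hypersurface is a linear functional on a space of polynomials. We stratify these functionals and count dimensions. Browning and Sawin \cite{BS} count non-free curves by the circle method, for exponentially many variables and characteristic $0$ or greater than $d$. The argument below works in every characteristic.

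\begin{prop}\label{prop-SRC}
Over an algebraically closed field, every smooth hypersurface $X\subset\PP^{N-1}$ of degree $d\geq2$ with $N>d^2$ is separably rationally connected.
\end{prop}

\begin{proof}
Let $f$ be an equation of $X$. Denote by $V_e$ the space of polynomials in $z$ of degree at most $e$, also viewed as binary forms of degree $e$. Put
$$M_e=\{x\in V_e^N:f(x)=0\},\qquad\rho=\limsup_{e\to\infty}\frac{\dim M_e}{e},$$
with $M_{-1}=\{0\}$. Counting equations gives $N-d\leq\rho\leq N$. Let $M_e^\circ\subset M_e$ be the locus without base points. Removing common factors gives
\begin{equation}\label{eq-base}
\dim M_e\leq\max_{0\leq e'\leq e}\bigl(\dim M_{e'}^\circ+e-e'\bigr).
\end{equation}
Assume that $X$ has no very free curve. We will show that $\rho\leq d(d-1)$, which contradicts $N>d^2$.

\medskip\noindent
\emph{Step 1. The functionals.}
Fix $e\geq2$, and put $m=e-1$ and $n=(d-1)e$. For $x\in M_e^\circ$, the forms $g_j=(\partial_jf)(x)\in V_n$ have no common zero on $\PP^1$. The bundle $x^*T_X$ is a quotient of the kernel of $(g_j):\OO(e)^N\to\OO(de)$. Since $H^1(\PP^1,x^*T_X(-2))\neq0$, the map $(g_j):V_{m-1}^N\to V_{de-2}$ is not surjective. So there is a nonzero functional $\alpha$ on $V_{de-2}$ such that every $g_j$ lies in
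$$\mc K_\alpha=\{g\in V_n:\alpha(gV_{m-1})=0\}.$$

The subspace $\mc K_\alpha$ has codimension exactly $m$. Otherwise $\alpha(\theta V_n)=0$ for some nonzero $\theta\in V_{m-1}$. Some linear combination $g$ of the $g_j$ is coprime to $\theta$ as a binary form. Then $gV_{m-1}+\theta V_n=V_{de-2}$, which forces $\alpha=0$.

Thus $M_e^\circ$ is covered by the closed cones
$$Y_\alpha=\{x\in M_e:(\partial_jf)(x)\in\mc K_\alpha\text{ for all }j\},$$
where $\alpha$ runs over the functionals for which $\mc K_\alpha$ has codimension $m$.

\medskip\noindent
\emph{Step 2. Degrees in $\mc K_\alpha$.}
Fix such an $\alpha$. Exactly $m$ integers in $[0,n]$ are not degrees of elements of $\mc K_\alpha$; call them \emph{gaps}. Let $P\in\mc K_\alpha$ be monic of least degree $a$. Then $a\leq m$. We define an integer $\gamma\geq0$ such that the set of gaps is
\begin{equation}\label{eq-gaps}
[0,a)\cup[a+\gamma,m+\gamma).
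\end{equation}
In particular $m+\gamma\leq n+1$.

If $a=m$, take $\gamma=0$. Suppose that $a<m$. Then $\alpha$ does not annihilate all multiples of $P$, since otherwise $\mc K_\alpha$ would have codimension at most $a$. Let $l$ be least with $\alpha(z^lP)\neq0$. Then $l\geq m$, and we put $\gamma=l-m+1$. The polynomials $z^jP$ with $0\leq j<\gamma$ lie in $\mc K_\alpha$. So the gaps below $a+\gamma$ are exactly $0,\dots,a-1$, and $[a+\gamma,n]$ contains $m-a$ further gaps.

Suppose that $g\in\mc K_\alpha$ has degree $\nu\in[a+\gamma,l]$. Then $z^{l-\nu}P\in V_{m-1}$, so $\alpha(z^{l-\nu}Pg)=0$. But $z^{l-\nu}g$ has degree $l$, so this value is a nonzero multiple of $\alpha(z^lP)$. This contradiction proves \eqref{eq-gaps}.

The functionals with given invariants $(a,\gamma)$ form a constructible set of dimension at most $de-1-\gamma$. This is clear if $a=m$. If $a<m$, then $P$ depends on $a\leq m-1$ parameters and imposes $l=m+\gamma-1$ independent linear conditions on $\alpha$.

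\medskip\noindent
\emph{Step 3. The dimension of $Y_\alpha$.}
The substitutions $z\mapsto\tau z$ preserve $M_e$. As $\tau\to\infty$, they degenerate $\mc K_\alpha$ to the span of the monomials whose exponents are not gaps. By semicontinuity of dimension for families of cones, $\dim Y_\alpha\leq\dim Y$. Here $Y$ is the cone of those $x\in M_e$ for which no gap occurs as an exponent in any $(\partial_jf)(x)$.

Suppose that a nonzero $x\in Y$ vanishes to order exactly $\nu$ at $z=0$. Its coefficient of $z^\nu$ is a nontrivial zero of $f$. Since $X$ is smooth, the gradient of $f$ along $x$ vanishes to order exactly $(d-1)\nu$. Hence $(d-1)\nu$ is not a gap. Put
$$\nu_0=\Bigl\lceil\frac{m+\gamma}{d-1}\Bigr\rceil\leq e+1.$$
By \eqref{eq-gaps}, at most $1+\gamma/(d-1)$ orders $\nu<\nu_0$ occur on $Y$.

Let $Y_\nu\subset Y$ be the cone of vectors of order at least $\nu$. The coefficient of $z^\nu$ maps $Y_\nu$ to the affine cone over $X$, and the fiber over the origin is $Y_{\nu+1}$. Every component of $Y_\nu$ meets this fiber. So $\dim Y_\nu\leq\dim Y_{\nu+1}+N-1$. Moreover $Y_\nu=Y_{\nu+1}$ if the order $\nu$ does not occur. Finally $Y_{\nu_0}\subset z^{\nu_0}M_{e-\nu_0}$. Therefore
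$$\dim Y_\alpha\leq(N-1)\Bigl(1+\frac{\gamma}{d-1}\Bigr)+\dim M_{e-\nu_0}.$$

\medskip\noindent
\emph{Step 4. The growth rate.}
Fix $\rho'>\rho$. Then $\dim M_j\leq\rho'j+O(1)$ for all $j\geq-1$. Steps 1 to 3 give, with a constant independent of $e$,
$$\dim M_e^\circ\leq\max_{\gamma\geq0}\Bigl(de+\frac{(N-d)\gamma}{d-1}+\rho'\Bigl(e-\frac{e+\gamma}{d-1}\Bigr)\Bigr)+O(1).$$
Since $\rho'>N-d$, the maximum is attained at $\gamma=0$. By \eqref{eq-base}, the same bound holds for $\dim M_e$. Letting $\rho'$ tend to $\rho$, we obtain $\rho\leq d+\rho-\rho/(d-1)$. That is, $\rho\leq d(d-1)$.
\end{proof}

\subsection{Finite Extensions}

We use three standard facts.
\begin{enumerate}
\item[(1)] If $k$ is $C_i$, then every finite extension of $k\lau{t}(u)$ is $C_{i+2}$. Over a $C_{i+2}$ field, $\ell$ forms of degree $d$ in more than $\ell d^{i+2}$ variables have a common nontrivial zero. See \cite{Lang}, \cite{Nagata}, \cite{Greenberg}.
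\item[(2)] Every two-dimensional complete local domain that contains a field and has residue field $k$ is finite and generically \'etale over a subring isomorphic to $k\pow{t,u}$. This is Gabber's refinement of Cohen's structure theorem, \cite[Th\'eor\`eme 7.1]{GO}.
\item[(3)] The completion of an excellent Henselian local domain $A$ is a domain, \cite[18.9.2]{EGA}. Every solution in $\widehat A$ of a finite system of polynomial equations over $A$ can be approximated to any order by solutions in $A$, \cite{Popescu}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The case $d=1$ is linear algebra, so let $d\geq2$. The field $K$ is infinite. By Bertini's theorem, intersecting with $\sigma+1$ general hyperplanes reduces Case 2 to Case 1. Treat Cases 1 and 3 together, with $\ell=1$ in Case 1.

By (3) we may assume that the local domain is complete. By (2), $K$ is then a finite separable extension of $K_0=k\lau{t,u}$, where $k$ is $C_i$. Write $K=K_0[\theta]/(g)$ with $g$ monic and separable of degree $n$. Write the defining forms of $X$ with coefficients that are polynomials in $\theta$ of degree less than $n$.

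Consider the affine space over $k$ that parameterizes a monic polynomial of degree $n$ together with $\ell$ such forms. Take the open subset where the polynomial is separable and the forms define a smooth complete intersection over the resulting \'etale algebra. Our data give a $K_0$-point $b$ of this open subset. Choose a principal open $B$ of the affine space that is contained in this subset and contains $b$.

Over $B$ we have a finite \'etale cover $B'\to B$ and a smooth family of complete intersections over $B'$. Let $\mc Y\to B$ be its Weil restriction, which is smooth and proper, \cite[Section 7.6]{BLR}. The norm of $\OO(1)$ is relatively ample, so $\mc Y$ is projective over $B$. Each geometric fiber is a product of $n$ smooth complete intersections of the given type. The factors are separably rationally connected. In Case 1 this is Proposition \ref{prop-SRC}. In Case 3 the Fano index $N-\ell d$ is at least $2$, so it follows from \cite{STZ} in characteristic greater than $d$, and from \cite[V.2.13]{K96} in characteristic $0$. Hence the products are separably rationally connected.

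By (1), the fiber of $\mc Y$ over every $k\lau{t}(u)$-point of $B$ has a rational point. By Proposition \ref{prop-transfer}, the set $\mc Y_b(K_0)=X(K)$ is nonempty.
\end{proof}

\end{document}
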